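\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Cx{\mathbb{C}}
\newcommand\Zint{\mathbb{Z}}
\newcommand\cN{\mathcal N}
\newcommand\cM{\mathcal M}
\newcommand\cK{\mathcal K}
\newcommand\cV{\mathcal V}
\newcommand\cH{\mathcal H}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\cI{\mathcal I}
\newcommand\pa{\partial}
\newcommand\nul{\operatorname{null}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Op{\operatorname{Op}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Absence of square integrable eigenfunctions]
{Absence of square integrable eigenfunctions of periodic Schr\"odinger
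operators on hyperbolic three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of results}

Let $X$ be three-dimensional hyperbolic space, of curvature $-1$, let
$\Delta\geq0$ be its Laplacian, and let $\Gamma$ be a lattice in the isometry
group of $X$. We consider $\Gamma$-invariant potentials $V$, real or complex,
with
\begin{equation}\label{eq:uloc}
\sup_{x\in X}\int_{B(x,1)}|V|^2<\infty.
\end{equation}
For cocompact $\Gamma$ this just means that $V\in L^2(\Gamma\backslash X)$, so
Coulomb singularities are allowed. We prove that $\Delta+V$ has no eigenvalues,
whatever the energy and the size of $V$.

\begin{thm}\label{thm:main}
Let $\Gamma$ and $V$ be as above, and let $\lambda\in\Cx$. The only solution
$\psi\in L^2(X)$ of $(\Delta+V-\lambda)\psi=0$ is $\psi=0$.
\end{thm}

By Sobolev embedding, $V$ is $\Delta$-bounded with relative bound zero. Hence
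distributional solutions in $L^2(X)$ lie in $H^2(X)$, which we take as the
domain throughout. For real $V$ the operator is self-adjoint, and the theorem
says that its spectrum is purely continuous.

Metrics of variable curvature are covered as well. If $g_0$ is the hyperbolic
metric, $g=\varphi^4g_0$ and $\psi=\varphi u$, then
\[
\varphi^5(\Delta_g+V-\lambda)u
=\big(\Delta-\varphi^{-1}\Delta\varphi+\varphi^4(V-\lambda)\big)\psi .
\]
When $\varphi$ is smooth, positive and cocompactly periodic,
Theorem~\ref{thm:main} applies to the right hand side and gives:

\begin{cor}\label{cor:conf}
Let $(M,g)$ be a closed three-manifold with $g$ conformal to a hyperbolic
metric. Then the Laplacian on the universal cover of $(M,g)$ has no $L^2$
eigenfunctions. The same holds after adding any potential $V\in L^2(M)$.
\end{cor}

For $\varphi$ close to $1$ in $C^2$ these covers have pinched negative curvature
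and bounded geometry. On manifolds with these two properties, Vasy and Wunsch
\cite{VW}, extending a theorem of Mazzeo \cite{Mazzeo}, excluded eigenfunctions
that decay faster than every exponential. Square integrable eigenfunctions can
occur even when the curvature tends to $-1$ at infinity; see \cite{Kumura,JL}.
The natural question is whether a cocompact group of isometries rules them out.
The convexity methods of Xavier \cite{Xavier} and Donnelly and Garofalo
\cite{DG} need conditions on the curvature that periodicity does not supply.
The closest result I know is that of Ballmann, Mukherjee and Polymerakis
\cite{BMP}. They obtain absolute continuity for homogeneous Hadamard manifolds,
and in negative curvature when the horospheres about some point at infinity all
have the same constant mean curvature. Corollary~\ref{cor:conf} answers the
question at all energies for the whole conformal class of every closed
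hyperbolic three-manifold.

In $\mathbb R^3$, the absence of eigenvalues for periodic, locally square
integrable potentials is a theorem of Thomas \cite{Thomas}. See
\cite{Kuchment} for a survey, \cite{KU} for certain conformal classes, and
\cite{FH} for generic coefficients. These results rest on Floquet theory, and
so on the commutativity of the lattice. For hyperbolic lattices one can still
form Bloch waves, as in \cite{MR}, but they do not decompose $L^2(X)$.

Our proof works for stationary random potentials, and it needs this generality
even in the periodic case. Write $G=\mathrm{PSL}_2(\Cx)$ for the group of
orientation preserving isometries of $X$.

\begin{thm}\label{thm:stat}
Let $G$ act on a standard probability space $(\Omega,\mu)$, preserving $\mu$.
Let $V_\omega(x)$ be a measurable function on $\Omega\times X$ with
$V_{g\omega}(gx)=V_\omega(x)$, satisfying \eqref{eq:uloc} uniformly in $\omega$.
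Then for each $\lambda\in\Cx$, the operator $\Delta+V_\omega-\lambda$ is
injective for almost every $\omega$.
\end{thm}

To deduce Theorem~\ref{thm:main}, replace $\Gamma$ by $\Gamma\cap G$, take
$\Omega=G/\Gamma$, and set $V_{g\Gamma}(x)=V(g^{-1}x)$. The resulting operators
are all unitarily equivalent to $\Delta+V$.

\begin{rem}
For real $V$, Theorem~\ref{thm:stat} says that the integrated density of states
is continuous. It does not exclude eigenvalues that depend on $\omega$. For
bounded potentials on Euclidean space of dimension at most three, continuity,
with a logarithmic modulus, was proved by Bourgain and Klein \cite{BK}.
\end{rem}

We replace the complex quasimomentum of Thomas by a large non-unitary
representation of $G$. Laplacians twisted in this way are studied in
\cite{Muller}. L\"uck \cite{Luck} asked whether such twisting preserves
normalized von Neumann dimensions of kernels. For finite matrices over group
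rings this was proved by Boschheidgen and Jaikin-Zapirain \cite{BJ} for sofic
groups and by Kielak and Sun \cite{KS} for locally indicable groups. Their
algebraic arguments do not apply directly to differential operators, and we
prove the inequality we need by a deformation. This is a form of bending
\cite{JM} along the walls of a right-angled reflection group, modelled on the
maps to right-angled Artin groups in \cite{HW}. The use of subharmonicity of
determinants goes back to \cite{CS,Brown}; compare also \cite{Liu}.

We do not exclude singular continuous spectrum, and we do not treat metrics
outside the hyperbolic conformal class. The proof is also specific to dimension
three, where the isometry group is a complex Lie group and there is a compact
right-angled polyhedron.

\section{The proofs}

It remains to prove Theorem~\ref{thm:stat}. Put $P=\Delta+V-\lambda$, with
$\omega$ suppressed. In \cite{VW} the operator is conjugated by $e^{\alpha r}$,
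and the key fact is that the real and imaginary parts of the result have a
positive commutator. We conjugate by an exponentially growing weight with values
in $\mathrm{GL}(U)$, for a vector space $U$, chosen so that for $V=0$ this
commutator vanishes. An $L^2$ eigenfunction multiplied by the weight need not be
in $L^2$, so we compare the sizes of kernels instead. If the kernel of $P$ has
dimension $d$ per unit cell, we show that the kernel of the conjugated operator
has dimension at least $d\dim U$ and at most $C\log\dim U$.

The weights are built from a fixed tiling, unrelated to $\Gamma$. Let
$D\subset X$ be the compact regular dodecahedron with right dihedral angles, and
let $o$ be its center. Let $H_a$, $1\leq a\leq12$, be the planes of its faces,
and $s_a$ the reflection in $H_a$. Write $a\sim b$ if $a\neq b$ and the two
faces meet; in that case $H_a\perp H_b$. By Poincar\'e's theorem (see
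\cite[Chapter~6]{Davis}), the group $W$ generated by the $s_a$ has the defining
relations $s_a^2=1$, and $s_as_b=s_bs_a$ for $a\sim b$. It has $D$ as a strict
fundamental domain, and the stabilizer of $x\in D$ is generated by the
reflections in the faces containing $x$. Let $\epsilon_a:W\to\{\pm1\}$ be the
character that is $-1$ on $s_a$ and $1$ on the other generators. Then
$\Lambda=\bigcap_a\ker\epsilon_a$ is a cocompact lattice in $G$.

Define continuous $\Lambda$-invariant functions $t_a$ by
\[
t_a(wx)=\epsilon_a(w)\operatorname{dist}(x,H_a),\qquad x\in D,\ w\in W.
\]
Choose $r_0>0$ so small that no point of $D$ is within $2r_0$ of both $H_a$ and
$H_b$, unless $a=b$ or $a\sim b$. We also require that the segment from $o$ to
the center of any face stay more than $2r_0$ from the planes of the other faces.
Near a point of $D$ where $|t_a|<2r_0$, the function $t_a$ is the signed
distance to $H_a$, since $s_a$ reverses that signed distance and $s_b$ preserves
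it for $b\sim a$. Thus $t_a$ is smooth on $\{|t_a|<2r_0\}$. Take a smooth real
function $\chi$ equal to $1$ on $(-\infty,-r_0]$ and to $0$ on $[r_0,\infty)$,
and set $\chi_a=\chi\circ t_a$. These functions are smooth and
$\Lambda$-invariant, and
\begin{equation}\label{eq:disjoint}
d\chi_a\wedge d\chi_b=0\quad\text{unless }a\sim b.
\end{equation}

By a \emph{module} we mean a finite dimensional complex vector space $U$ with
endomorphisms $L_1,\dots,L_{12}$ such that $[L_a,L_b]=0$ for $a\sim b$. By
\eqref{eq:disjoint}, the closed form $\alpha=\sum L_a\,d\chi_a$ satisfies
$\alpha\wedge\alpha=0$. There is therefore a unique $\theta:X\to\mathrm{GL}(U)$
with
\[
d\theta=\theta\alpha,\qquad\theta(o)=1 .
\]
This is our weight. The conjugated operator $P_U=\theta^{-1}P\theta$ is
\begin{equation}\label{eq:PU}
P_Uu=Pu-2\sum_aL_a\langle d\chi_a,du\rangle+\sum_a(\Delta\chi_a)L_au
-\sum_{a,b}\langle d\chi_a,d\chi_b\rangle L_aL_bu .
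\end{equation}
The new coefficients are smooth and $\Lambda$-invariant. We let $P_U$ act in
$L^2(X;U)$, with domain $H^2(X;U)$, using any inner product on $U$.

Kernels will be measured by von Neumann dimension; see \cite{Atiyah,LPV}. Let
$F$ be a bounded fundamental domain for $\Lambda$, and consider a Hermitian
vector bundle over $X$ with a unitary action of $\Lambda$. The essentially
bounded measurable families $T=(T_\omega)$ of operators on its $L^2$ sections
with $T_{\gamma\omega}=\gamma T_\omega\gamma^{-1}$, $\gamma\in\Lambda$, form a
von Neumann algebra $\cN$. It carries the faithful normal semifinite trace
\[
\tau(T)=\int_\Omega\Tr(1_FT_\omega1_F)\,d\mu(\omega).
\]
A \emph{subspace} $\cK$ is the range of a projection in $\cN$, and $\dim\cK$ is
the trace of that projection. We write $\nul T=\dim\ker T$. If $T$ is a bounded
covariant family, possibly between two different bundles, polar decomposition
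gives
\begin{equation}\label{eq:rank}
\dim\cK=\dim(\cK\cap\ker T)+\dim\overline{T\cK}.
\end{equation}

An element $A\in\cN$ is \emph{$\tau$-compact} if $\|A(1-e)\|$ can be made
arbitrarily small with $e$ a projection of finite trace. Such elements form a
closed $*$-ideal, which contains every $A$ with $\|A\|_2^2:=\tau(A^*A)<\infty$.
The operator $(\Delta+1)^{-1/2}$ is $\tau$-compact, because the spectral
projections of $\Delta$ on bounded sets have finite trace. So is the bounded
operator $V(\Delta+1)^{-1}$: the Green function is square integrable in
dimension three, so $\|V(\Delta+1)^{-1}\|_2<\infty$. By \eqref{eq:PU},
\begin{equation}\label{eq:TU}
T_U=P_U(\Delta+1)^{-1}\quad\text{is the identity plus a $\tau$-compact operator.}
\end{equation}
Set
\[
n(U)=\nul P_U=\nul T_U,\qquad d=\nul P .
\]
The two nullities defining $n(U)$ agree by \eqref{eq:rank}, which also shows
that $n(U)$ does not depend on the inner product. Both $n(U)$ and $d$ are finite
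by \eqref{eq:TU}. As $\tau$ is faithful, Theorem~\ref{thm:stat} is the statement
that $d=0$.

We now choose the modules that give the upper bound. For an integer $l\geq1$,
let $S_l=\operatorname{Sym}^{2l}\Cx^2$, a holomorphic representation of $G$ of
dimension $2l+1$. Let $(\rho,U_l)$ be the representation of the full isometry
group induced from $S_l$. Its restriction to $G$ is $S_l\oplus\overline{S_l}$,
with the second summand antiholomorphic. Since $\rho$ is defined on $W$, the
operators
\[
L_a=\frac{i\pi}{2}\,(1-\rho(s_a))
\]
make $U_l$ a module, and $e^{\pm L_a}=\rho(s_a)$.

\begin{lemma}\label{lemma:upper}
There is a constant $C$, independent of $l$, such that
$n(U_l)\leq C\log(l+2)$.
\end{lemma}

\begin{proof}
Along the segment from $wo$ to $ws_ao$ the function $\chi_a$ changes by $\pm1$,
and the other $\chi_b$ are constant. Hence $\theta(ws_ao)=\theta(wo)\rho(s_a)$,
and so $\theta(wo)=\rho(w)$ for all $w\in W$. As $\alpha$ is
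$\Lambda$-invariant, it follows that $\theta(\gamma x)=\rho(\gamma)\theta(x)$
for $\gamma\in\Lambda$.

Let $K\cong\mathrm{PSU}(2)$ be the stabilizer of $o$ in $G$. Normalize Haar
measure so that it projects to the volume of $X=G/K$. Give $U_l$ a $K$-invariant
inner product in which the two summands are orthogonal. The space
\[
\cH=\{f\in L^2(G;U_l):\ f(gk)=\rho(k)^{-1}f(g)\ \text{for }k\in K\}
\]
consists of the $L^2$ sections of a homogeneous bundle over $X$. To
$u\in L^2(X;U_l)$ associate
\begin{equation}\label{eq:f}
f(g)=\rho(g)^{-1}\theta(go)\,u(go).
\end{equation}
The matrix $\rho(g)^{-1}\theta(go)$ is a continuous function on the compact
space $\Lambda\backslash G$. So \eqref{eq:f} is a $\Lambda$-equivariant bounded
isomorphism onto $\cH$. Its norm depends on $l$, but by \eqref{eq:rank} it
preserves dimensions. Let $\cK$ be the image of $\ker P_{U_l}$.

Let $\pa_Y$ be the left invariant vector field on $G$ given by
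$Y\in\mathfrak{sl}_2(\Cx)$. Choose coordinates so that $K=\mathrm{PSU}(2)$, and
let $Z_1,Z_2,Z_3$ be the Pauli matrices divided by $2$. They give an orthonormal
basis of $T_oX$, while the $iZ_m$ span the Lie algebra of $K$. The two Casimir
operators
\[
\cC_\pm=-\sum_{m=1}^3(\pa_{Z_m}\pm i\,\pa_{iZ_m})^2
\]
are bi-invariant. On right $K$-invariant functions both equal
$-\sum\pa_{Z_m}^2=\Delta$, because $[Z_m,iZ_m]=0$. By the Cauchy--Riemann
equations, $\cC_+$ commutes with multiplication by holomorphic functions, and
$\cC_-$ with multiplication by antiholomorphic ones. Let $\cC$ act as $\cC_+$ on
$S_l$-valued functions and as $\cC_-$ on $\overline{S_l}$-valued functions. Then
$\cC$ commutes with $\rho(g)^{-1}$, so \eqref{eq:f} carries
$\theta^{-1}\Delta\theta$ to $\cC$. Therefore every $f\in\cK$ satisfies
\begin{equation}\label{eq:Cf}
(\cC-1)f=-V'f\in\cH,\qquad V'=V-\lambda+1 .
\end{equation}

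We use the Plancherel theorem of Gelfand and Naimark for $G$; see
\cite[Chapters~II and~XI]{Knapp}. For $j\in\Zint$ and $\nu>0$, let $\pi_{j,\nu}$
be the unitary principal series representation induced from the character
$\exp(\zeta Z_3)\mapsto e^{i\nu\re\zeta+ij\im\zeta}$. Then $L^2(G)$ is the
direct integral of the $\pi_{j,\nu}\otimes\pi_{j,\nu}^*$ with respect to the
measure $c_0(j^2+\nu^2)\,d\nu$, for a constant $c_0>0$. The irreducible
representation of $K$ of dimension $2l+1$ occurs in $\pi_{j,\nu}$ once if
$|j|\leq l$, and otherwise not at all. The infinitesimal character of
$\pi_{j,\nu}$ gives $\cC_\pm$ the values $1+(\nu\pm ij)^2$. Thus $\cC$ is a
normal operator, and
\begin{equation}\label{eq:modulus}
|\cC-1|=j^2+\nu^2 .
\end{equation}
The Plancherel transform may be applied to the distributional equation
\eqref{eq:Cf}, as one sees by convolving on the left with test functions.

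A bounded function $\sigma(j,\nu)\geq0$ defines a multiplier $\Op(\sigma)$ on
$L^2(G)$, and hence on $\cH$. Suppose that
\[
\kappa_l(\sigma)=c_0\sum_{|j|\leq l}\int_0^\infty\sigma(j,\nu)(j^2+\nu^2)\,d\nu
\]
is finite. On the subspace of $L^2(G)$ of right $K$-type $S_l$, the multiplier
is convolution with a function whose value at the identity is
$(2l+1)\kappa_l(\sigma)$. That subspace consists of $2l+1$ copies of the
$S_l$-valued part of $\cH$, and $\overline{S_l}\cong S_l$ as representations of
$K$. So on $\cH$ the kernel of $\Op(\sigma)$ has trace $2\kappa_l(\sigma)$ at
each point of the diagonal. For a bounded covariant scalar function
$\phi_\omega(x)$ we get
\begin{equation}\label{eq:trace}
\tau(\bar\phi\Op(\sigma)\phi)
=2\kappa_l(\sigma)\int_\Omega\int_F|\phi_\omega|^2\,dx\,d\mu .
\end{equation}

Let $E$ be the multiplier given by the indicator function of $j^2+\nu^2\leq1$.
By \eqref{eq:trace}, $\tau(E)$ is bounded independently of $l$. Let
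$Q=(\cC-1)^{-1}(1-E)$. By \eqref{eq:modulus}, $Q^*Q=\Op(\sigma)$, where
$\sigma=(j^2+\nu^2)^{-2}$ for $j^2+\nu^2>1$ and $\sigma=0$ otherwise. For this
$\sigma$,
\[
\kappa_l(\sigma)=c_0\Big(1+\pi\sum_{j=1}^l\frac1j\Big).
\]
Let $\Pi$ be the projection onto $\cK\cap\ker E$. Equation \eqref{eq:Cf} gives
$\Pi=-QV'\Pi$. Let $V'_k$ equal $V'$ where $|V'|\leq k$, and $0$ elsewhere. Then
$QV'_k\Pi_\omega\to QV'\Pi_\omega$ strongly, so Fatou's lemma and
\eqref{eq:trace} give
\[
\tau(\Pi)=\|QV'\Pi\|_2^2\leq\sup_k\|QV'_k\|_2^2
\leq2\kappa_l(\sigma)\int_\Omega\int_F|V'_\omega|^2\,dx\,d\mu .
\]
Finally, $n(U_l)=\dim\cK\leq\tau(\Pi)+\tau(E)$ by \eqref{eq:rank}.
\end{proof}

For the lower bound we need a substitute for analytic Fredholm theory. Let
$T(z)$ be a holomorphic family in $\cN$, defined near $0$. Its \emph{jet} $J_NT$
is the operator of multiplication by $T(z)$ on vector valued polynomials modulo
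$z^N$. It is a triangular $N\times N$ matrix over $\cN$, and we measure its
kernel with the trace $\tau\otimes\Tr$.

\begin{lemma}\label{lemma:jets}
Let $T(z)=1+A(z)$, where $A$ is a polynomial with $\tau$-compact coefficients,
and let $\delta\geq0$. The following are equivalent:
\begin{enumerate}
\item $\nul T(z)\geq\delta$ for all $z\in\Cx$;
\item $\nul T(z)\geq\delta$ for all real $z$;
\item $\nul J_NT\geq N\delta$ for all $N\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (i) implies (ii). Assume (ii), and take distinct real numbers
$z_1,\dots,z_N$. Multiplication by $T(z)$ on polynomials modulo $\prod(z-z_k)$
is similar to $\bigoplus T(z_k)$, so it has nullity at least $N\delta$. In the
basis $1,z,\dots,z^{N-1}$ it tends in norm to $J_NT$ as the $z_k$ tend to $0$.
Fix $0<\eta<1$. Once the distance between the two operators is less than $\eta$,
the spectral projection $1_{[0,\eta)}(|J_NT|)$ is injective on the kernel of the
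approximating operator. Its trace is therefore at least $N\delta$. This trace is
finite, as $J_NT-1$ is $\tau$-compact. Letting $\eta\to0$ gives (iii).

Now assume (iii), and suppose that $\nul T(z_0)<\delta$ for some $z_0$. We first
pass to an algebra with finite trace. Fix $R>|z_0|$, and choose a projection $e$
of finite trace with $\|A(z)(1-e)\|\leq1/2$ for $|z|\leq R$. Then
\[
T=\big(1+A(1-e)\big)(1+A'e),\qquad A'=\big(1+A(1-e)\big)^{-1}A .
\]
The factor $1+A'e$ is block triangular, with diagonal blocks $S=e+eA'e$ and
$1-e$. So $T$ is obtained from $S\oplus(1-e)$ by multiplying on both sides by
invertible holomorphic families. Hence $S(z)\in e\cN e$ has the same nullity as
$T(z)$ for $|z|<R$, and $\nul J_NS=\nul J_NT$.

Let $p\leq e$ be the spectral projection of $|S(z_0)|$ on $(\eta,\infty)$, with
$\eta>0$ so small that $\delta'=\delta-\tau(e-p)>0$. The family
\[
S_1(z)=pS(z_0)^*S(z)p
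\]
takes values in $\cM=p\cN p$, and is invertible there at $z=z_0$. The kernel
$\cK_N$ of $J_NS_1$ contains those elements of $\ker J_NS$ whose coefficients
lie in the range of $p$. By \eqref{eq:rank},
$\dim\cK_N\geq N\delta-N\tau(e-p)=N\delta'$.

Let $\cV_N$ be the closure of the image of $\cK_N$ under evaluation at $0$. The
kernel of this evaluation is $z\cK_{N-1}$, so
$\dim\cK_N=\sum_{k\leq N}\dim\cV_k$. The $\cV_k$ decrease and have finite
dimension, so $\dim\cV_N\geq\delta'$ for every $N$. Fix $N$. By polar
decomposition and a spectral cutoff, evaluation has a bounded covariant right
inverse on the range of some projection $q\in\cM$ with $\tau(q)\geq\delta'/2$.
That is, there is a polynomial $f(z)$ with coefficients in $\cM q$ such that
$f(0)=q$ and $S_1(z)f(z)=O(z^N)$. The family $B(z)=p-q+f(z)$ is invertible in
$\cM$ near $0$, and
\begin{equation}\label{eq:factor}
S_1(z)B(z)=\big(S_1(z)(p-q)+z^{-N}S_1(z)f(z)\big)\,(p-q+z^Nq),
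\end{equation}
where the first factor on the right is holomorphic.

For $Y\in\cM$, the logarithm of the Fuglede--Kadison determinant is
$\tau(\log|Y|)\in[-\infty,\infty)$. It is additive on products and is at most
$\tau(p)\log\|Y\|$; see \cite{FK,Brown}. Put $h(z)=\tau(\log|S_1(z)|)$. From
\eqref{eq:factor} we obtain, for every $N$,
\begin{equation}\label{eq:lelong}
h(z)\leq\tfrac12N\delta'\log|z|+C_N\qquad\text{for small }z\neq0.
\end{equation}
On the other hand, $h$ is subharmonic on $|z|<R$, as in \cite{Brown}. Indeed,
$2h$ is the decreasing limit as $\varepsilon\downarrow0$ of
$\tau\log(S_1^*S_1+\varepsilon)$, and
\[
\pa_z\pa_{\bar z}\,\tau\log(S_1^*S_1+\varepsilon)
=\varepsilon\,\tau\big((S_1^*S_1+\varepsilon)^{-1}(\pa_zS_1)^*
(S_1S_1^*+\varepsilon)^{-1}\pa_zS_1\big)\geq0 .
\]
Since $h(z_0)>-\infty$, the mean of $h$ on $|z|=r$ is a finite convex function
of $\log r$. It is therefore at least $C\log r$ for some $C$ and all small $r$.
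This contradicts \eqref{eq:lelong} for large $N$, and proves (i).
\end{proof}

We apply this to the deformation $L_a\mapsto zL_a$. When the $L_a$ are
skew-adjoint and $z$ is real, the weight is unitary and the dimension of the
kernel is known. The jets of these special deformations turn out to control the
jets of all the others.

\begin{lemma}\label{lemma:lower}
For every module $U$ we have $n(U)\geq d\dim U$.
\end{lemma}

\begin{proof}
Let $\cR$ be the algebra with generators $x_1,\dots,x_{12}$ and relations
$x_ax_b=x_bx_a$ for $a\sim b$, and let $\cI$ be the ideal generated by the
$x_a$. Our modules are the finite dimensional $\cR$-modules. The function $n$ is
additive on direct sums. If $U'\subset U$ is a submodule, then $P_U$ is block
triangular by \eqref{eq:PU}, and \eqref{eq:rank} gives
\begin{equation}\label{eq:subadd}
n(U)\leq n(U')+n(U/U').
\end{equation}
Call $U$ \emph{nilpotent} if $\cI^NU=0$ for some $N$. Such a module has a
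filtration on whose quotients all $L_a$ vanish, so $n(U)\leq d\dim U$ by
\eqref{eq:subadd}. Call a nilpotent module \emph{tight} if equality holds.
Direct sums of tight modules are tight. So are their submodules and quotients,
since a strict inequality for $U'$ or $U/U'$ would give one for $U$ by
\eqref{eq:subadd}.

For any module $U$, let $U(z)$ be the same space with the operators $zL_a$. Let
$U^{(N)}=U\otimes\Cx[z]/(z^N)$, with the operators $L_a\otimes z$; this module
is annihilated by $\cI^N$. By \eqref{eq:PU} and \eqref{eq:TU}, the family
$T(z)=T_{U(z)}$ is of the type considered in Lemma~\ref{lemma:jets}, and
$J_NT=T_{U^{(N)}}$. Taking $\delta=d\dim U$ there, we see that it suffices to
prove that \emph{every nilpotent module is tight}.

Suppose first that the $L_a$ are skew-adjoint. Then $\theta$ is unitary. If
$\Pi$ is the projection onto $\ker P$, the projection onto $\ker P_U$ is
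$\theta^{-1}(\Pi\otimes1)\theta$. Since $\theta$ commutes with $1_F$, its trace
is $d\dim U$. The same applies to $U(z)$ for all real $z$. By
Lemma~\ref{lemma:jets}, $U^{(N)}$ is tight for every $N$.

Now fix $N$. We construct a skew-adjoint module on which the distinct monomials
of $\cR$ of degree less than $N$ act by linearly independent operators. There is
a pair of Hermitian matrices whose words of length less than $N$ are linearly
independent. Indeed, a pair of complex matrices with this property is given by
left multiplication on the free algebra on two letters, modulo words of length
$N$. The property follows from the non-vanishing of a polynomial in the entries,
and a nonzero polynomial cannot vanish on all Hermitian pairs.

For each set $c=\{a,b\}$ with $a\neq b$ and $a\not\sim b$, let $Y_a^c,Y_b^c$ be
such a Hermitian pair, acting on a space $U_c$. Put $Y^c_{a'}=1$ for
$a'\notin c$, and define
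\[
U=\bigotimes_cU_c,\qquad L_a=i\bigotimes_cY_a^c .
\]
The $L_a$ are skew-adjoint. They commute when $a\sim b$, since then no $c$
contains both indices. Up to a power of $i$, a word in the $L_a$ is the tensor
product over $c$ of the words obtained by erasing all letters outside $c$.

These erased words determine the monomial in $\cR$. This is the projection
lemma of \cite{CP}, whose proof we recall. Suppose that two words have the same
erasures, and that the first begins with $a$. Since $a$ belongs to some $c$, it
occurs in the second word. Every letter $b$ preceding its first occurrence there
satisfies $b\sim a$, for otherwise the erasures for $\{a,b\}$ would begin with
different letters. So $a$ can be moved to the front, and we conclude by
induction on the length. Distinct monomials of degree less than $N$ thus act by
distinct tensor products of linearly independent words, as required.

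It follows that $\cR/\cI^N$ acts faithfully on the tight module $U^{(N)}$.
Applying its elements to a basis of $U^{(N)}$ embeds $\cR/\cI^N$ as a submodule
of a finite direct sum of copies of $U^{(N)}$. Hence $\cR/\cI^N$ is tight. Every
nilpotent module is a quotient of a finite direct sum of copies of $\cR/\cI^N$,
for some $N$, and is therefore tight.
\end{proof}

Since $\dim U_l=2(2l+1)$, Lemmas~\ref{lemma:upper} and~\ref{lemma:lower} give
\[
2(2l+1)\,d\leq n(U_l)\leq C\log(l+2)\qquad\text{for all }l\geq1 .
\]
Letting $l\to\infty$ shows that $d=0$. This proves Theorem~\ref{thm:stat}, and
with it Theorem~\ref{thm:main} and Corollary~\ref{cor:conf}.\qed

\end{document}
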